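\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amssymb,amsfonts,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sr}{SR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}

\title{Zeros of Systems of Quadratic Forms over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

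\begin{document}
\maketitle

\begin{abstract}
This paper concerns Artin's problem on the common zeros of $R$ quadratic forms over a $p$-adic field whose residue field has $q$ elements. We obtain four results. (1) A nontrivial zero exists as soon as there are $(16\lceil\log_q 3R\rceil+26)R$ variables. The previous bound valid for all $p$-adic fields was $2R^2+O(1)$, and the conjectured bound is $4R+1$. (2) If $q$ is odd and $q/\log q$ exceeds a suitable multiple of $R$, then $(8+\varepsilon)R$ variables are enough. (3) Both statements follow from an essentially sharp bound for the number of matrices of low rank in a linear space all of whose subspaces have large slice rank. (4) As a consequence of (1), a smooth complete intersection of $R$ quadrics over $\mathbb{Q}$ in at least $CR\log(2R)$ variables has a rational point whenever it has a real point, where $C$ is an absolute constant.
\end{abstract}

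\section{Introduction}
Given a finite extension $\K$ of $\mathbb{Q}_p$ with residue field $\F_q$ and a positive integer $R$, let $\beta(R;\K)$ be the largest $n$ for which some system of $R$ quadratic forms in $n$ variables over $\K$ has no nontrivial common zero. Hasse's theorem says that $\beta(1;\K)=4$, and forms in disjoint sets of variables show that $\beta(R;\K)\ge 4R$. This invariant enters the known bounds for $p$-adic zeros of forms of higher degree \cite{HBicm} and the computation of the $u$-invariant of $p$-adic function fields \cite{Leep13}. It is also needed to turn a Hasse principle into an existence theorem for rational points. For smooth complete intersections of $R$ quadrics over $\mathbb{Q}$, the Hasse principle is known with $9R$ variables \cite{RM18} (see \cite{KY26} for recent work), whereas local solubility has so far required about $2R^2$ variables.

The basic problem is to determine how fast $\beta(R;\K)$ grows with $R$. The expected answer is a special case of a conjecture of Artin.

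\begin{conjecture}[Artin's conjecture for systems of quadratic forms]\cite{Artin,HB10}\label{conj:artin}
For every finite extension $\K/\mathbb{Q}_p$ and every $R\ge1$, we have $\beta(R;\K)=4R$.
\end{conjecture}

Artin's prediction fails in degree four \cite{Terjanian}, but no counterexample is known among systems of quadratic forms. Conjecture~\ref{conj:artin} holds for $R=2$ \cite{Demyanov,BLM62}, and for $R=3$ when $q\ge 11$ \cite{Schuur}. For each $R$ it holds over $\mathbb{Q}_p$ for all sufficiently large $p$, by the theorem of Ax and Kochen \cite{AK65}. Heath-Brown \cite{HB10} proved it for all $\K$ with $q\ge(2R)^R$. For a fixed field, however, the available bounds are quadratic. Following Schmidt \cite{Schmidt80} and Leep \cite{Leep84}, Martin \cite{Martin97} showed that
\begin{equation}\label{eq:martin}
\beta(R;\K)\le 2R^2+2,
\end{equation}
and later refinements affect only the constant term (see \cite{HBicm}). We know of no earlier bound of order $o(R^2)$ for any fixed $\K$, and of no earlier bound of order $R$ when $q$ is polynomial in $R$.

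\subsection*{Main results}
In Theorem~\ref{thm:main}, we prove that
\begin{equation}\label{eq:main}
\beta(R;\K)<\bigl(16\lceil\log_q 3R\rceil+26\bigr)R
\end{equation}
for all $\K$ and $R$, with no restriction on the residue characteristic or the ramification. This determines the exponent of growth: $\beta(R;\K)=R^{1+o(1)}$, uniformly in $\K$. The bound is better than \eqref{eq:martin} for every $\K$ once $R\ge80$, and it is linear in $R$ whenever $q\ge R^{\delta}$ for a fixed $\delta>0$. In Theorem~\ref{thm:large}, we lower it to $(8+\varepsilon)R$ when $q$ is odd and $q/\log q\ge C(\varepsilon)R$. We do not prove Conjecture~\ref{conj:artin} itself. For small $q$ we lose a factor of order $\log R$, and in the range of Theorem~\ref{thm:large} we lose a factor close to $2$ for odd $q$. In Corollary~\ref{cor:rational}, we combine \eqref{eq:main} with \cite{RM18} to find rational points on intersections of quadrics.

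The outer frame of the proof is that of Heath-Brown \cite{HB10}. One passes to a minimal model of the system, counts the zeros of its reduction by Gauss sums, discards the singular ones and applies Hensel's lemma. If $A_\lambda$, $\lambda\in\F_q^R$, are the matrices in the linear span of the reduction, then the argument succeeds when
\begin{equation}\label{eq:sum}
\sum_{\lambda\in\F_q^R}q^{-a\rk A_\lambda}
\end{equation}
is close to $1$ for $a=1/2$. In \cite{HB10} the matrices of a given rank are counted through the dimension and the degree of a determinantal variety, and the degree is responsible for the condition $q\ge(2R)^R$.

We treat \eqref{eq:sum} as a question about tensors. For $a=1$ it equals $q^{R-\AR(A)}$, where $\AR(A)$ is the analytic rank of the trilinear form $A_\lambda(x,y)$. Moreover, minimality of the model says that every subspace of the span has large slice rank. The known comparisons of analytic rank with slice rank and partition rank \cite{AKZ21,CM22,Lampert25,CY26} hold up to a constant factor, while we need the difference $R-\AR(A)$ itself to be small. In Theorem~\ref{thm:decay}, we show that it decays exponentially as the ratio of slice rank to dimension grows. A bound for the number of matrices of low rank follows in Corollary~\ref{cor:count}.

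The main idea comes from the work of Chen and Ye \cite[Sections~3 and~4]{CY25} on the stability of analytic rank under field extensions. They use interpolation, in the tradition of \cite{CC88}, to compare a direct sum of copies of a tensor with its Kronecker product by a multiplication tensor. They then apply an invariant which is additive and monotone. We apply the same comparison to $q$ copies of $A$ and to the multiplication of polynomials, which turns a direct sum of matrices into a block Hankel matrix. In order not to lose a constant factor, we retain all $qR$ parameters and reveal the Hankel matrix one antidiagonal at a time, much as in the Berlekamp--Massey algorithm \cite{Massey}. The outcome is the functional inequality of Proposition~\ref{prop:ineq}.

Table~\ref{tab:summary} collects the resulting upper bounds.

\begin{table}[!htbp]
\centering
\begin{tabular}{l|l|l}
Residue field & Upper bound for $\beta(R;\K)$ & Reference\\ \hline
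any $q$ & $2R^2+2$ & \cite{Martin97}\\
any $q$ & $O(R\log 2R)$ & Theorem~\ref{thm:main}\\
$q\ge R^{\delta}$ & $(16/\delta+74)R$ & Theorem~\ref{thm:main}\\
$q$ odd, $q/\log q\ge C(\varepsilon)R$ & $(8+\varepsilon)R$ & Theorem~\ref{thm:large}\\
$q\ge(2R)^R$ & $4R$ & \cite{HB10}
\end{tabular}
\caption{Summary of bounds}\label{tab:summary}
\end{table}

\section{Notations}
We identify a matrix $M\in\F_q^{n_1\times n_2}$ with the bilinear form $M(x,y)=x^{\mathsf T}My$. For a pair $\mathsf U=(\mathsf U_1,\mathsf U_2)$ of subspaces $\mathsf U_i\subseteq\F_q^{n_i}$, we write $M|_{\mathsf U}$ for the restriction of $M$ to $\mathsf U_1\times\mathsf U_2$, and we set $\codim\mathsf U\coloneqq\codim\mathsf U_1+\codim\mathsf U_2$. The symbol $\log$ without a subscript denotes the natural logarithm.

\subsection{Linear families of matrices}
A \emph{family of dimension $R$} is a linear map $A:\F_q^R\to\F_q^{n_1\times n_2}$, $\lambda\mapsto A_\lambda$. Given $c>0$, we call $A$ \emph{$c$-balanced} if
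\begin{equation}\label{eq:balanced}
\dim\{\lambda\in\F_q^R: A_\lambda|_{\mathsf U}=0\}\le c\codim\mathsf U\quad\text{for every pair }\mathsf U.
\end{equation}
In terms of the slice rank of a space of matrices \cite{AKZ21,CY25}, this means that $\dim\Lambda\le c\,\sr(A(\Lambda))$ for all subspaces $\Lambda\subseteq\F_q^R$. A $c$-balanced family is $c'$-balanced for every $c'\ge c$.

Let $A$ be $c$-balanced. For a real number $a\ge0$, a pair $\mathsf U$ and a bilinear form $M$ on $\mathsf U_1\times\mathsf U_2$, put
\[
\Phi_a(\mathsf U,M)\coloneqq\sum_{\lambda\in\F_q^R}q^{-a\rk(A_\lambda|_{\mathsf U}-M)}.
\]
The \emph{analytic corank function} of $(A,c)$ is
\begin{equation}\label{eq:G}
G(a)\coloneqq\max_{\mathsf U,M}\bigl(\log_q\Phi_a(\mathsf U,M)-c\codim\mathsf U\bigr),
\end{equation}
where the maximum is over a finite set. Thus
\begin{equation}\label{eq:Gbound}
\Phi_a(\mathsf U,M)\le q^{G(a)+c\codim\mathsf U}\quad\text{for all }\mathsf U\text{ and }M.
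\end{equation}
In particular, the sum \eqref{eq:sum} is at most $q^{G(a)}$.

For a system $Q=(Q_1,\dots,Q_R)$ of quadratic forms on $\F_q^n$, we write $Q_\lambda\coloneqq\sum_i\lambda_iQ_i$. Its \emph{polar family} is
\[
A_\lambda(x,y)\coloneqq Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y).
\]
The differential of $Q_\lambda$ at $x$ is $A_\lambda(x,\cdot)$. A zero $x$ of $Q$ is \emph{nonsingular} if $A_\lambda(x,\cdot)\ne0$ for all $\lambda\neq0$, that is, if the Jacobian matrix at $x$ has rank $R$. Such an $x$ is nonzero.

\subsection{Basic properties}
The following three elementary facts will be used below.

\begin{lemma}[Limit of the analytic corank]\label{lem:basic}
The function $G$ is nonincreasing, $0\le G(a)\le R$, and $\lim_{a\to\infty}G(a)=0$.
\end{lemma}
\begin{proof}
Each $\Phi_a(\mathsf U,M)$ is nonincreasing in $a$ and at most $q^R$. Taking $\codim\mathsf U=0$ and $M=0$ gives $G(a)\ge0$. As $a\to\infty$, the sum $\Phi_a(\mathsf U,M)$ tends to the number of solutions of $A_\lambda|_{\mathsf U}=M$. By \eqref{eq:balanced}, this number is at most $q^{c\codim\mathsf U}$. Since the maximum in \eqref{eq:G} is over a finite set, the limit of $G$ is $0$.
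\end{proof}

\begin{lemma}[Rank of a block matrix]\cite{MS74}\label{lem:block}
Let $P,P',P''$ be matrices, possibly empty, of compatible sizes. There exist a pair of subspaces $\mathsf V=(\mathsf V_1,\mathsf V_2)$ and a matrix $N$ such that
\[
\codim\mathsf V_1=\rk\begin{bmatrix}P\\P''\end{bmatrix}-\rk P,\qquad
\codim\mathsf V_2=\rk\begin{bmatrix}P&P'\end{bmatrix}-\rk P,
\]
and for every matrix $X$ of the appropriate size,
\[
\rk\begin{bmatrix}P&P'\\P''&X\end{bmatrix}=\rk P+\codim\mathsf V+\rk\bigl((X-N)|_{\mathsf V}\bigr).
\]
\end{lemma}
\begin{proof}
After invertible operations within the first block row and the first block column, we have
\[
P=\begin{bmatrix}I&0\\0&0\end{bmatrix},\qquad P'=\begin{bmatrix}B_1\\B_2\end{bmatrix},\qquad P''=\begin{bmatrix}C_1&C_2\end{bmatrix}.
\]
Let $\mathsf V_1$ be the left kernel of $C_2$, let $\mathsf V_2$ be the right kernel of $B_2$, and let $N\coloneqq C_1B_1$. The codimensions are as stated. Clearing $B_1$ and $C_1$ by means of $I$ shows that the rank in question is
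\[
\rk P+\rk\begin{bmatrix}0&B_2\\C_2&X-N\end{bmatrix}.
\]
In bases adapted to $\mathsf V_1$ and $\mathsf V_2$, the rows of $B_2$ and the columns of $C_2$ clear every entry of $X-N$ outside the block $(X-N)|_{\mathsf V}$. So the last rank is $\rk B_2+\rk C_2+\rk((X-N)|_{\mathsf V})$.
\end{proof}

\begin{lemma}[Gauss sums]\label{lem:gauss}
Let $\chi$ be a nontrivial additive character of $\F_q$. If $f$ is a quadratic form on a finite-dimensional $\F_q$-space $\mathsf W$, with polar form $B$, then
\[
\Bigl|\frac1{|\mathsf W|}\sum_{x\in\mathsf W}\chi(f(x))\Bigr|\le q^{-\rk B/2}.
\]
\end{lemma}
\begin{proof}
The square of the left side is $|\mathsf W|^{-2}\sum_{h}\chi(f(h))\sum_x\chi(B(x,h))$. The inner sum vanishes unless $h$ lies in the kernel of $B$, which has density $q^{-\rk B}$. This argument is valid in every characteristic.
\end{proof}

\section{Direct sums and block Hankel matrices}
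Let $Z_0,Z_1,\dots$ be bilinear forms on a fixed pair of spaces $\mathsf U_1\times\mathsf U_2$. For $i,j\ge0$, we consider the block Hankel matrix and its rank
\[
H_{ij}\coloneqq(Z_{i'+j'})_{0\le i'\le i,\;0\le j'\le j},\qquad h_{ij}\coloneqq\rk H_{ij}.
\]
We set $h_{ij}\coloneqq0$ if $i=-1$ or $j=-1$, and define
\begin{align*}
\delta_{ij}&\coloneqq h_{ij}-h_{i-1,j}-h_{i,j-1}+h_{i-1,j-1},\\
\gamma_{ij}&\coloneqq(h_{i-1,j}-h_{i-1,j-1})+(h_{i,j-1}-h_{i-1,j-1}).
\end{align*}
Telescoping gives
\begin{equation}\label{eq:telescope}
h_{ij}=\sum_{i'\le i,\;j'\le j}\delta_{i'j'},\qquad
\gamma_{ij}=\sum_{i'<i}\delta_{i'j}+\sum_{j'<j}\delta_{ij'}.
\end{equation}
In this section we bound the rank of a direct sum from below in terms of these numbers. We begin with the interpolation step of \cite{CY25}, written for matrices.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $X_t$, $t\in\F_q$, be bilinear forms on $\mathsf U_1\times\mathsf U_2$, and put
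\begin{equation}\label{eq:moments}
Z_s\coloneqq\sum_{t\in\F_q}t^sX_t,\qquad s\ge0,
\end{equation}
where $0^0=1$. Then $h_{q-1,q-1}\le\sum_t\rk X_t$.
\end{lemma}
\begin{proof}
For polynomials $u(z)=\sum_{i<q}u_iz^i$ and $v(z)=\sum_{j<q}v_jz^j$ with $u_i\in\mathsf U_1$ and $v_j\in\mathsf U_2$, we have
\[
\sum_{t\in\F_q}X_t(u(t),v(t))=\sum_{i,j<q}Z_{i+j}(u_i,v_j).
\]
Hence $H_{q-1,q-1}$ is the pullback of $\bigoplus_tX_t$ by the evaluation maps. Rank is additive on direct sums and does not increase under pullbacks.
\end{proof}

\begin{lemma}\label{lem:increment}
For all $i,j\ge0$, there are a pair $\mathsf V^{ij}$ of subspaces of $\mathsf U_1$ and $\mathsf U_2$, of total codimension $\gamma_{ij}$, and a bilinear form $N_{ij}$ such that
\[
\delta_{ij}=\rk\bigl((Z_{i+j}-N_{ij})|_{\mathsf V^{ij}}\bigr).
\]
The data $\mathsf V^{ij}$, $N_{ij}$ and $\gamma_{ij}$ depend only on $Z_0,\dots,Z_{i+j-1}$. In particular, $\delta_{ij}\ge0$.
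\end{lemma}
\begin{proof}
The form $Z_{i+j}$ occurs in $H_{ij}$ only as the bottom right block, and all the other blocks have smaller index. Apply Lemma~\ref{lem:block} with $P=H_{i-1,j-1}$ and $X=Z_{i+j}$. The two matrices obtained from $P$ by adjoining $P'$ and $P''$ are $H_{i-1,j}$ and $H_{i,j-1}$.
\end{proof}

We will average over each antidiagonal with the weights
\[
\theta_{ij}\coloneqq2^{-(i+j)}\binom{i+j}{i},\qquad\text{and we set}\qquad\tau_s\coloneqq\max_{i+j=s}\theta_{ij}.
\]
Then $\sum_{i+j=s}\theta_{ij}=1$. Pascal's rule shows that $\tau_s$ is nonincreasing. We have $\tau_0=1$ and $\tau_1=1/2$, and $\tau_s\to0$ by Stirling's formula.

\begin{lemma}\label{lem:walk}
For all $i,j\ge0$, we have $\sum_{i'>i}\theta_{i'j}+\sum_{j'>j}\theta_{ij'}\le2$.
\end{lemma}
\begin{proof}
Consider the random walk which starts at $(0,0)$ and at each step increases one of the two coordinates by $1$, each with probability $1/2$. It visits $(i',j')$ with probability $\theta_{i'j'}$. So the left side is the expected number of visits to the two rays $\{(i',j):i'>i\}$ and $\{(i,j'):j'>j\}$.

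Both coordinates are nondecreasing along the walk. Hence it meets at most one of the rays, and it never returns to a ray that it has left. Once on a ray, it leaves with probability $1/2$ at each step, so the expected number of visits is then $2$.
\end{proof}

\begin{proposition}[Rank of a direct sum]\label{prop:directsum}
Let $a,c\ge0$, and let $Z_s$ be given by \eqref{eq:moments}. Then
\[
a\sum_{t\in\F_q}\rk X_t\ \ge\ \sum_{i+j<q}\bigl((a-2c)\delta_{ij}+c\,\theta_{ij}\gamma_{ij}\bigr).
\]
\end{proposition}
\begin{proof}
Let $D\coloneqq\sum_{i+j<q}\delta_{ij}$. All $\delta_{ij}$ are nonnegative, so \eqref{eq:telescope} and Lemma~\ref{lem:interp} give $D\le h_{q-1,q-1}\le\sum_t\rk X_t$. By \eqref{eq:telescope} and Lemma~\ref{lem:walk},
\[
\sum_{i+j<q}\theta_{ij}\gamma_{ij}\le\sum_{i+j<q}\delta_{ij}\Bigl(\sum_{i'>i}\theta_{i'j}+\sum_{j'>j}\theta_{ij'}\Bigr)\le2D.
\]
Thus the right side of the asserted inequality is at most $(a-2c)D+2cD=aD$.
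\end{proof}

\section{Analytic corank of a balanced family}
Throughout this section, $A$ is a $c$-balanced family of dimension $R\ge1$ over $\F_q$, and $G$ is the function \eqref{eq:G}. The next inequality compares $q$ independent copies of $A$ with the $q$ antidiagonals of a Hankel matrix.

\begin{proposition}[Interpolation inequality]\label{prop:ineq}
For every $a\ge2c$, we have
\[
q\,G(a)\le\sum_{s=0}^{q-1}G\Bigl(\frac{a-2c}{\tau_s}\Bigr).
\]
\end{proposition}
\begin{proof}
Put $b\coloneqq a-2c$. Choose $\mathsf U$ and $M$ attaining the maximum in \eqref{eq:G}, and let $w\coloneqq\codim\mathsf U$. For a tuple $(\lambda_t)_{t\in\F_q}$ of vectors in $\F_q^R$, write $X_t\coloneqq A_{\lambda_t}|_{\mathsf U}-M$. Then
\begin{equation}\label{eq:power}
q^{q(G(a)+cw)}=\Phi_a(\mathsf U,M)^q=\sum_{(\lambda_t)}q^{-a\sum_t\rk X_t}.
\end{equation}
Define $\mu_s\coloneqq\sum_tt^s\lambda_t$ and $\sigma_s\coloneqq\sum_tt^s$. The forms \eqref{eq:moments} are
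\[
Z_s=A_{\mu_s}|_{\mathsf U}-\sigma_sM.
\]
The Vandermonde matrix is invertible, so $(\lambda_t)\mapsto(\mu_0,\dots,\mu_{q-1})$ is a bijection of $(\F_q^R)^q$. By Proposition~\ref{prop:directsum}, the right side of \eqref{eq:power} is at most
\begin{equation}\label{eq:chain}
\sum_{\mu_0,\dots,\mu_{q-1}}\ \prod_{s=0}^{q-1}f_s,\qquad\text{where}\quad
f_s\coloneqq\prod_{i+j=s}\Bigl(q^{-(b/\theta_{ij})\delta_{ij}-c\gamma_{ij}}\Bigr)^{\theta_{ij}}.
\end{equation}
Here $f_s$ depends only on $\mu_0,\dots,\mu_s$.

Fix $s<q$ and $\mu_0,\dots,\mu_{s-1}$, and let $i+j=s$. By Lemma~\ref{lem:increment}, this fixes $\gamma_{ij}$, $\mathsf V^{ij}$ and $N_{ij}$, and
\[
\delta_{ij}=\rk\bigl(A_{\mu_s}|_{\mathsf V^{ij}}-(\sigma_sM+N_{ij})|_{\mathsf V^{ij}}\bigr).
\]
The pair $\mathsf V^{ij}$ has codimension $w+\gamma_{ij}$ in the ambient spaces. Therefore \eqref{eq:Gbound} and the monotonicity of $G$ yield
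\[
\sum_{\mu_s\in\F_q^R}q^{-(b/\theta_{ij})\delta_{ij}-c\gamma_{ij}}\le q^{G(b/\theta_{ij})+cw}\le q^{G(b/\tau_s)+cw}.
\]
Since $\sum_{i+j=s}\theta_{ij}=1$, H\"older's inequality gives
\[
\sum_{\mu_s}f_s\le q^{G(b/\tau_s)+cw},
\]
uniformly in $\mu_0,\dots,\mu_{s-1}$.

We now sum \eqref{eq:chain} over $\mu_{q-1},\mu_{q-2},\dots,\mu_0$, in this order. Comparing with \eqref{eq:power}, we obtain
\[
q\,(G(a)+cw)\le\sum_{s=0}^{q-1}\bigl(G(b/\tau_s)+cw\bigr).
\]
The terms containing $w$ cancel.
\end{proof}

\begin{theorem}[Decay of the analytic corank I]\label{thm:decay}
Let $k\ge0$ be an integer. If $a\ge(4k+6)c$, then
\[
G(a)\le\frac{R}{(q-1)q^k},\qquad\text{and hence}\qquad q^{G(a)}\le\exp(R/q^k).
\]
\end{theorem}
\begin{proof}
Write $g_j\coloneqq G(2cj)$ for integers $j\ge0$. By Lemma~\ref{lem:basic}, this sequence is nonincreasing, bounded by $R$, and tends to $0$. We have $\tau_0=1$ and $\tau_s\le1/2$ for $s\ge1$. So Proposition~\ref{prop:ineq} gives $qg_j\le g_{j-1}+(q-1)g_{2j-2}$ for $j\ge1$, that is,
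\begin{equation}\label{eq:recursion}
(q-1)(g_j-g_{2j-2})\le g_{j-1}-g_j.
\end{equation}
For $j\ge3$, we may replace $g_{2j-2}$ in \eqref{eq:recursion} by $g_{j+1}$, which is at least as large. Summing over all $j\ge3$ gives
\[
(q-1)g_3\le g_2\le R.
\]
For $j\ge4$, we may replace it by $g_{j+2}$. Summing over all $j\ge m$, where $m\ge4$, gives $(q-1)(g_m+g_{m+1})\le g_{m-1}$. Consequently,
\[
q\,g_{m+1}\le2(q-1)g_{m+1}\le g_{m-1},\qquad m\ge4.
\]
By induction, $g_{2k+3}\le q^{-k}g_3$, which proves the first inequality. The second follows from $\log q\le q-1$.
\end{proof}

\begin{corollary}[Number of matrices of low rank]\label{cor:count}
For every $r\ge0$, the number of $\lambda\in\F_q^R$ with $\rk A_\lambda\le r$ is at most $3\,(q^{10}R^4)^{cr}$.
\end{corollary}
\begin{proof}
Take $k\coloneqq\lceil\log_qR\rceil$ and $a\coloneqq(4k+6)c$, so that $R\le q^k\le qR$. The number in question is at most $q^{ar}q^{G(a)}$, and $q^{G(a)}\le\exp(1)$ by Theorem~\ref{thm:decay}.
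\end{proof}

For diagonal matrices, the rank is the Hamming weight. Corollary~\ref{cor:count} is thus a counterpart, for the rank metric, of Karger's bound for the number of small cuts in a graph \cite{Karger} and of its extension to linear codes by Khanna, Putterman and Sudan \cite{KPS24}.

When $q$ is large, most of the terms in Proposition~\ref{prop:ineq} are negligible, and we can take $a$ close to $2c$.

\begin{proposition}[Decay of the analytic corank II]\label{prop:decay2}
For every $\eta>0$, there is a constant $C\coloneqq C(\eta)$ such that $G(a)\le CR/q$ whenever $a\ge(2+\eta)c$.
\end{proposition}
\begin{proof}
Choose $s_0=s_0(\eta)$ with $\eta/\tau_{s_0}\ge10$. For $s\ge s_0$, Theorem~\ref{thm:decay} with $k=1$ gives
\[
G\bigl((a-2c)/\tau_s\bigr)\le G(10c)\le R/q.
\]
The terms with $s<s_0$ are at most $R$ each. Hence $qG(a)\le(s_0+1)R$ by Proposition~\ref{prop:ineq}.
\end{proof}

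\begin{remark}\label{rmk:sharp}
The rate of decay in Theorem~\ref{thm:decay} is best possible up to a constant factor in the exponent. Take $A_\lambda=\diag(\lambda_1I_m,\dots,\lambda_RI_m)$. A subspace of $\F_q^R$ of dimension $k$ contains a vector with at least $k$ nonzero coordinates, and a matrix vanishing on $\mathsf U$ has rank at most $\codim\mathsf U$. So this family is $c$-balanced with $c=1/m$. The sum \eqref{eq:sum} equals $(1+(q-1)q^{-a/c})^R$, and it is less than $2$ only if $a>c\log_qR$.
\end{remark}

\section{Zeros of systems of quadratic forms}
We first apply the analytic corank to systems over $\F_q$. The count follows the scheme of \cite{HB10}.

\begin{lemma}\label{lem:nonsingular}
Let $Q$ be a system of $R$ quadratic forms on $\F_q^n$ whose polar family $A$ is $c$-balanced, where $c\le1/4$. Put $\Gamma\coloneqq q^{G(1/2)}$. Then $Q$ has at least $(2-\Gamma^2)q^{n-R}$ nonsingular zeros.
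\end{lemma}
\begin{proof}
For a subspace $\mathsf W\subseteq\F_q^n$, let $N(\mathsf W)$ be the number of zeros of $Q$ in $\mathsf W$. By orthogonality of characters,
\begin{equation}\label{eq:fourier}
N(\mathsf W)=q^{-R}\sum_{\mu\in\F_q^R}\sum_{x\in\mathsf W}\chi(Q_\mu(x)).
\end{equation}
From \eqref{eq:Gbound} we have
\begin{equation}\label{eq:tail}
\sum_{\lambda\ne0}q^{-\rk A_\lambda/2}\le\Gamma-1.
\end{equation}
Separating the term $\mu=0$ in \eqref{eq:fourier} and using Lemma~\ref{lem:gauss}, we get $N(\F_q^n)\ge(2-\Gamma)q^{n-R}$.

Every singular zero, including $x=0$, lies in $\ker A_\lambda$ for some $\lambda\ne0$. Fix such a $\lambda$, and put $\mathsf W\coloneqq\ker A_\lambda$ and $r\coloneqq\rk A_\lambda$. The pair $(\mathsf W,\mathsf W)$ has codimension $2r$. So \eqref{eq:fourier}, Lemma~\ref{lem:gauss} and \eqref{eq:Gbound} give
\[
N(\mathsf W)\le q^{n-r-R}\,\Phi_{1/2}\bigl((\mathsf W,\mathsf W),0\bigr)\le\Gamma q^{n-R-(1-2c)r}\le\Gamma q^{n-R}q^{-r/2}.
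\]
By \eqref{eq:tail}, there are at most $\Gamma(\Gamma-1)q^{n-R}$ singular zeros. It remains to note that $(2-\Gamma)-\Gamma(\Gamma-1)=2-\Gamma^2$.
\end{proof}

From now on, $\K$ is a finite extension of $\mathbb{Q}_p$, with ring of integers $\OO$, uniformizer $\pi$, residue field $\F_q$, and valuation $v$ normalized by $v(\pi)=1$. A system of quadratic forms over $\K$ is \emph{anisotropic} if it has no nontrivial zero over $\K$. The next lemma is the minimization procedure of \cite{BLM62,HB10}. We include a proof.

\begin{lemma}[Minimal models]\label{lem:minimal}
Let $n\ge R$. If there is an anisotropic system of $R$ quadratic forms in $n$ variables over $\K$, then there is one with coefficients in $\OO$ whose reduction $\overline Q$ has the following property. Whenever $\Lambda\subseteq\F_q^R$ and $\mathsf W\subseteq\F_q^n$ are subspaces such that $\overline Q_\lambda|_{\mathsf W}=0$ for all $\lambda\in\Lambda$, we have
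\begin{equation}\label{eq:minimal}
\dim\Lambda\le\frac{2R}{n}\codim\mathsf W.
\end{equation}
\end{lemma}
\begin{proof}
Let $Q$ be anisotropic. The function $\max_i|Q_i(x)|$ is bounded away from zero on the compact set of primitive vectors of $\OO^n$. Hence all systems sufficiently close to $Q$ are anisotropic. Let $\Delta$ be the invariant of degree $m$ provided by Lemma~\ref{lem:invariant}. It does not vanish on a nonempty open set, so we may assume that $\Delta(Q)\ne0$.

For $h\in\GL_R(\K)$ and $g\in\GL_n(\K)$, the system $hQ(gx)$ is again anisotropic. Over $\overline\K$, each of $h$ and $g$ is a scalar multiple of a matrix of determinant $1$. Therefore
\begin{equation}\label{eq:valuation}
v\bigl(\Delta(hQ(gx))\bigr)=v(\Delta(Q))+m\Bigl(\frac{v(\det h)}{R}+\frac{2v(\det g)}{n}\Bigr).
\end{equation}
Some of these systems have coefficients in $\OO$, and for them $v(\Delta)$ is a nonnegative integer. Replace $Q$ by one for which this integer is least.

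Let $\Lambda$ and $\mathsf W$ be as in the statement, and put $k\coloneqq\dim\Lambda$ and $w\coloneqq\codim\mathsf W$. Acting by $\GL_R(\OO)\times\GL_n(\OO)$, which preserves $v(\Delta)$, we may suppose that $\overline Q_1,\dots,\overline Q_k$ vanish on the subspace $x_1=\dots=x_w=0$. Substitute $\pi x_i$ for $x_i$ for $i\le w$, and then divide the first $k$ forms by $\pi$. The resulting system has coefficients in $\OO$. By \eqref{eq:valuation} and minimality, $-k/R+2w/n\ge0$.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $n>2R$, and put
\[
c_0\coloneqq\begin{cases}2R/n&\text{if $q$ is odd},\\ 2R/(n-2R)&\text{if $q$ is even}.\end{cases}
\]
If there is an anisotropic system of $R$ quadratic forms in $n$ variables over $\K$, then there is a system of $R$ quadratic forms on $\F_q^n$ which has no nonsingular zero and whose polar family is $c_0$-balanced.
\end{lemma}
\begin{proof}
Take the reduction $\overline Q$ from Lemma~\ref{lem:minimal}, and let $A$ be its polar family. By Hensel's lemma, a nonsingular zero of $\overline Q$ would lift to a nontrivial zero over $\K$. So there is none.

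Given a pair $\mathsf U$, let $\Lambda\coloneqq\{\lambda:A_\lambda|_{\mathsf U}=0\}$, $k\coloneqq\dim\Lambda$ and $\mathsf W\coloneqq\mathsf U_1\cap\mathsf U_2$. Then $\codim\mathsf W\le\codim\mathsf U$. If $q$ is odd, then $\overline Q_\lambda(x)=A_\lambda(x,x)/2$ vanishes on $\mathsf W$ for every $\lambda\in\Lambda$. So \eqref{eq:minimal} gives $k\le c_0\codim\mathsf U$.

Suppose that $q$ is even. For $\lambda\in\Lambda$, the form $\overline Q_\lambda|_{\mathsf W}$ has no cross terms. Since $\F_q$ is perfect, it is the square of a linear form. Applying this to a basis of $\Lambda$, we find a subspace of codimension at most $k$ in $\mathsf W$ on which all $\overline Q_\lambda$ with $\lambda\in\Lambda$ vanish. Now \eqref{eq:minimal} gives $nk\le2R(\codim\mathsf U+k)$, which is again $k\le c_0\codim\mathsf U$.
\end{proof}

\begin{theorem}[Zeros over $p$-adic fields I]\label{thm:main}
Let $\K$ be a finite extension of $\mathbb{Q}_p$ with residue field $\F_q$. Any $R$ quadratic forms over $\K$ in
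\[
n\ge\bigl(16\lceil\log_q3R\rceil+26\bigr)R
\]
variables have a nontrivial common zero over $\K$.
\end{theorem}
\begin{proof}
Put $k\coloneqq\lceil\log_q3R\rceil$ and $c\coloneqq1/(8k+12)$. The hypothesis says that $2R/(n-2R)\le c$. Suppose that the system is anisotropic. By Lemma~\ref{lem:reduction}, there is a system over $\F_q$ with a $c$-balanced polar family and no nonsingular zero.

Since $(4k+6)c=1/2$ and $q^k\ge3R$, Theorem~\ref{thm:decay} gives $\Gamma=q^{G(1/2)}\le\exp(1/3)$. Thus $\Gamma^2\le\exp(2/3)<2$, and Lemma~\ref{lem:nonsingular} produces a nonsingular zero. This is a contradiction.
\end{proof}

If $q\ge R^\delta$, then $\lceil\log_q3R\rceil\le1/\delta+3$. This gives the third row of Table~\ref{tab:summary}. Replacing Theorem~\ref{thm:decay} by Proposition~\ref{prop:decay2} leads to a better constant for larger residue fields.

\begin{theorem}[Zeros over $p$-adic fields II]\label{thm:large}
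For every $\varepsilon>0$, there is a constant $C\coloneqq C(\varepsilon)$ with the following property. If $q/\log q\ge CR$, then $\beta(R;\K)<(8+\varepsilon)R$ when $q$ is odd, and $\beta(R;\K)<(10+\varepsilon)R$ when $q$ is even.
\end{theorem}
\begin{proof}
Put $c\coloneqq2/(8+\varepsilon)<1/4$. If the conclusion fails, then Lemma~\ref{lem:reduction} provides a system over $\F_q$ with a $c$-balanced polar family and no nonsingular zero. We have $1/2=(2+\varepsilon/4)c$. So Proposition~\ref{prop:decay2} gives
\[
\Gamma\le\exp\bigl(C_1R\,(\log q)/q\bigr),
\]
where $C_1$ depends only on $\varepsilon$. With $C\coloneqq3C_1$ we obtain $\Gamma\le\exp(1/3)$, which contradicts Lemma~\ref{lem:nonsingular}.
\end{proof}

Rydin Myerson \cite[Theorem~1.2 and Lemma~1.1]{RM18} proved that a smooth complete intersection of $R$ quadrics in $\mathbb{P}^{n-1}_{\mathbb{Q}}$ satisfies the Hasse principle if $n\ge9R$. Theorem~\ref{thm:main} supplies the $p$-adic points for all primes $p$, so we arrive at the following statement. Using \eqref{eq:martin} in its place requires $n$ to be of size $2R^2$.

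\begin{corollary}[Rational points]\label{cor:rational}
Let $X\subseteq\mathbb{P}^{n-1}_{\mathbb{Q}}$ be a smooth complete intersection of $R$ quadrics, where $n\ge(16\lceil\log_23R\rceil+26)R$. Then $X(\mathbb{Q})\neq\emptyset$ if and only if $X(\mathbb{R})\ne\emptyset$.
\end{corollary}

By Remark~\ref{rmk:sharp}, the logarithm in Theorem~\ref{thm:main} cannot be removed by a better estimate for \eqref{eq:sum}. Indeed, fix $q$ and $m\ge3$, and take $R$ nondegenerate forms in disjoint sets of $m$ variables. Nonsingular zeros exist, but they make up an exponentially small proportion of all zeros. A linear bound for every $\K$ would follow from Lemma~\ref{lem:reduction} and a positive answer to the next question, which we leave open.

\begin{question}
Is there an absolute constant $c>0$ such that every system of quadratic forms over a finite field with a $c$-balanced polar family has a nonsingular zero?
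\end{question}

\appendix
\section{An invariant of systems of quadratic forms}
The group $\SL_R\times\SL_n$ acts on systems of $R$ quadratic forms in $n$ variables, by linear combinations of the forms and linear changes of the variables. We use the following theorem of Kempf and Ness \cite{KN79}. Let a complex reductive group act linearly on a finite-dimensional Hermitian space, whose norm is invariant under a maximal compact subgroup. If a vector is a critical point of the squared norm on its orbit, then this orbit is closed.

\begin{lemma}\label{lem:invariant}
If $n\ge R$, then there is a nonzero homogeneous polynomial $\Delta$ of positive degree in the coefficients of the system, with integer coefficients, which is invariant under $\SL_R\times\SL_n$ over every field of characteristic zero.
\end{lemma}
\begin{proof}
Over $\mathbb{C}$, regard a system as a tuple $(B_1,\dots,B_R)$ of symmetric matrices, with squared norm $\sum_i\tr(B_iB_i^*)$. Let $\zeta$ be a primitive $n$-th root of unity, and take $B_i\coloneqq\diag(\zeta^{i},\zeta^{2i},\dots,\zeta^{ni})$. Since $R\le n$, the Gram matrix $(\tr(B_iB_j^*))_{i,j}$ is $nI_R$. We also have $\sum_iB_iB_i^*=\sum_iB_i^*B_i=RI_n$. Hence the derivative of the squared norm vanishes along every pair of traceless matrices, and the orbit of this tuple is closed.

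Invariants of a reductive group separate disjoint closed orbits. Applying this to our orbit and to $\{0\}$, we obtain a nonzero homogeneous invariant of positive degree. The invariants of a given degree are the solutions of a linear system with rational coefficients, so we may choose one with integer coefficients. Its invariance is a polynomial identity over $\mathbb{Q}$, and therefore holds over every field of characteristic zero.
\end{proof}

\end{document}
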